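# Three random phase masks suffice: sharp spectral asymptotics and exact recovery for coded diffraction patterns

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a flat signal in $\mathbb C^n$ can be recovered, in nearly linear time, from three Fourier intensity patterns taken through independent random phase masks. Two phase masks never suffice. Earlier efficient recovery guarantees for independent random masks needed at least of order $\log n$ masks. We also determine the asymptotic performance of spectral initialization, and its optimal design, for any fixed number of masks and general noise. The formulas are those of the Haar model, as had been predicted from simulations.

## 1. Introduction

Let $G$ be a finite abelian group of order $n$, such as $\mathbb Z_n$ or $\mathbb Z_N^2$. Let $F_{\omega a}=n^{-1/2}\chi_\omega(a)$ be its unitary Fourier transform. A *random phase mask* is $D_l=\operatorname{diag}(d_{l,a})$, where $d_{l,a}=e^{i\theta_{l,a}}$ and the angles are independent and uniform. The *coded diffraction patterns* of $x\in\mathbb C^G$ are
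$$y_l=|U_lx|^2,\qquad U_l=FD_l,\qquad l=1,\dots,L .$$

Fix $A>0$, and call $x\ne0$ *flat* if $\|x\|_\infty\le(\log n)^A\|x\|/\sqrt n$. Some such condition is needed, since all coordinate vectors give the same data. Throughout, $L$ is fixed and $(G,x)$ is an arbitrary deterministic sequence with $n\to\infty$. "Whp" means with probability tending to one.

### Previous results

*Spectral methods.* For Gaussian sensing vectors, Lu and Li [LL] and Mondelli and Montanari [MM] found the exact performance of spectral initialization. Luo, Alghamdi and Lu [LAL] found the optimal preprocessing.

For coded diffraction, simulations agree instead with the model in which the sensing matrix is a Haar-distributed isometry [MDX, MKLZ]. The Haar model was solved in [DBMM], and orthogonally invariant designs were treated in [ZJVM]. These proofs use rotational invariance.

For structured matrices, Dudeja and Bakhshizadeh [DB] proved universality for a fixed number of linearized message-passing steps, with Hadamard sensing and a Gaussian signal. Related universality results for a fixed number of steps appear in [DLS, WZF, GJKP]. They do not exclude spurious extreme eigenvalues, so they do not identify the leading eigenvector.

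*Exact recovery.* Candès, Li and Soltanolkotabi [CLS] proved that $O(\log^4n)$ random masks suffice and asked for the optimal number. The bound was improved to $O(\log^2n)$ in [GKK], and to $O(\log n)$ by Huang and Li [HL]; see also [CJWX, HW]. These results allow arbitrary signals and use masks with random moduli. For masks that erase coordinates, order $\log n$ is necessary [GKK, HL].

Designed interferometric masks [CESV] and oversampled patterns [FS] are different measurement models. In practice, three random masks are observed to work [HBT].

### New results

**Theorem 1.**

1. Let $L=3$ and let $x$ be flat. Whp, for every $\delta\in(0,\frac12)$, the algorithm of Section 7 returns $u$ with $\min_\phi\|u-e^{i\phi}x\|\le\delta\|x\|$ after $n(\log n)^{C}\log(1/\delta)$ arithmetic operations. Here $C=C(A)$.
2. The same holds for every nonzero $x$, given the three patterns $|FD_lFD_0x|^2$, where $D_0$ is one further independent phase mask.
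3. For $n\ge2$ and any two phase masks, Lebesgue-almost every $x$ is not determined up to phase by its two patterns.

Parts 1 and 2 are new. Part 3 is essentially known [FSC], and we include a short proof.

For the spectral theorem we allow noise. Let $L\ge2$ and $\alpha=L-1$. We observe $Y_{l,\omega}=\mathcal Q(|(U_lx)_\omega|,\xi_{l,\omega})$, where $\|x\|^2=n$ and the $\xi_{l,\omega}$ are i.i.d. and independent of the masks. The spectral estimator is a unit leading eigenvector $u_1$ of
$$M=\sum_{l=1}^LU_l^*\operatorname{diag}\big(\mathcal T(Y_l)\big)U_l .$$
Its *overlap* is $|\langle x,u_1\rangle|^2/n$.

Let $Z\sim\mathcal{CN}(0,1)$, $Y=\mathcal Q(|Z|,\xi)$ and $T=\mathcal T(Y)$. Call $\mathcal T$ *admissible* if:

- it is bounded, and $T_{\max}:=\sup\mathcal T=\operatorname{ess\,sup}T$;
- $z\mapsto\mathcal T(\mathcal Q(|z|,\xi))$ is almost surely continuous at $Z$;
- $\mathbb P(T=T_{\max})<\alpha/L$.

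The last condition excludes a top eigenvalue of macroscopic multiplicity. For $\zeta>T_{\max}$ define
$$g=\mathbb E\frac1{\zeta-T},\quad c=\frac1{g(\zeta-T)}-1,\quad \sigma^2=\mathbb Ec^2,\quad\kappa=\mathbb E|Z|^2c,\quad\lambda=L\zeta-\frac\alpha g .$$
The function $\lambda(\zeta)$ is convex by Cauchy–Schwarz, and $\lambda'=1-\alpha\sigma^2$. Hence $\mathcal I=\{\zeta>T_{\max}:\alpha\sigma^2<1\}$ is a half-line $(\zeta_0,\infty)$. Put $\lambda_0=\lambda(\zeta_0+)$, and on $\mathcal I$ put
$$\tau=\frac{\alpha(\mathbb E|Z|^2c^2-\kappa^2)}{1-\alpha\sigma^2},\qquad \rho=\frac{(1+\kappa)^2}{(1+\kappa)^2+L\tau/\alpha}.$$

**Theorem 2.** Let $x$ be flat and $\mathcal T$ admissible. Then $\lambda_2(M)\le\lambda_0+o_{\mathbb P}(1)$, and the following hold in probability.

1. If $\kappa(\zeta_*)=1/\alpha$ for some $\zeta_*\in\mathcal I$, then $\zeta_*$ is unique, $\lambda_1(M)\to\lambda(\zeta_*)>\lambda_0$, and the overlap tends to $\rho(\zeta_*)$.
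2. Otherwise $\lambda_1(M)\to\lambda_0$. If moreover $\sup_{\mathcal I}\kappa<1/\alpha$, the overlap tends to $0$.
3. Let $m=\mathbb E[|Z|^2\mid Y]$. Put $\rho_*=0$ if $\mathbb Em^2\le L/\alpha$. Otherwise put
$$\rho_*=\frac L{L+\alpha\tau_*},\qquad\text{where }\tau_*>0\text{ is the unique solution of}\quad\mathbb E\frac m{m+\tau}=\frac1{\tau+L/\alpha}.$$
Every admissible $\mathcal T$ has overlap at most $\rho_*+o_{\mathbb P}(1)$. If $\rho_*>0$, the functions $\max(1-1/m,-R)$ satisfy the condition in part 1 for large $R$, and their values $\rho(\zeta_*)$ tend to $\rho_*$. If $\inf m>0$, then $1-1/m$ gives exactly $\rho_*$.

These functions are admissible for the noiseless, Poisson and Gaussian channels. So the preprocessing $1-1/m$ of [LAL] is also optimal for coded diffraction. The threshold is $L>1+\alpha_{\rm weak}$, where $\alpha_{\rm weak}=1/(\mathbb Em^2-1)$ is the Gaussian threshold. Without noise, $\rho_*=0$ for two masks and $\rho_*\approx0.57$ for three.

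The proofs rest on three results: a no-outlier theorem in which the weights depend on the masks (Section 3), state evolution for a growing number of iterations (Section 5), and a uniform local growth inequality for three masks (Section 6).

## 2. Preliminaries

Normalize $\|x\|^2=n$, and write
$$\varepsilon=n^{-1/2},\qquad \hat x=\varepsilon x,\qquad P=\hat x\hat x^*,\qquad P^\perp=I-P,\qquad z_l=U_lx .$$
The space $x^\perp$ is the complex orthogonal complement. The letters $C,c_0$ denote positive constants, and $\Lambda$ denotes a fixed power of $\log n$. They may change from line to line.

**Concentration.** We use two standard consequences of the logarithmic Sobolev inequality on the torus [Le]. A $1$-Lipschitz function of $\theta$ deviates from its mean by $t$ with probability at most $Ce^{-c_0t^2}$. Also, for $p\ge2$,
$$\|H-\mathbb EH\|_{L^p}\le C\sqrt p\,\big\||\nabla H|\big\|_{L^p}.\tag{1}$$
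The map $\theta\mapsto z_l$ is $\|x\|_\infty$-Lipschitz.

**Multipliers and words.** Operators are real-linear unless stated otherwise, so their entries are real $2\times2$ blocks. A *multiplier* is a family of maps
$$f(z,\xi)w=f_0(z,\xi)w+f_2(z,\xi)\bar w,\qquad f(e^{i\phi}z,\xi)=e^{i\phi}f(z,\xi)e^{-i\phi}.$$
We require that $f$ is continuous in $z$, has a limit at infinity, and depends on $\xi$ only through a finite partition.

The multiplier is *centered* if $\mathbb Ef(Z,\xi)=0$. Put
$$\sigma^2(f)=\mathbb E\big(|f_0|^2+|f_2|^2\big),\qquad f_{(l)}=U_l^*\operatorname{diag}\big(f(z_l,\xi_l)\big)U_l .$$
We call $f_{(l)}$ a *letter of colour $l$*. A *word* is a product of letters in which adjacent colours differ.

Call $f$ *band-limited* if its entries are Fourier transforms, in $z$, of compactly supported finite measures. Such multipliers are uniformly dense: approximate first, then average over rotations.

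**Symmetry.** Replacing $D_l$ by $e^{i\phi}\operatorname{diag}(\chi)D_l$, for a character $\chi$, preserves the law of the masks. It translates $z_l$ and multiplies it by $e^{i\phi}$. In particular, the law of $z_{l,\omega}$ does not depend on $\omega$.

Without noise, this substitution leaves every word unchanged. For any operator $W$ with this invariance,
$$\mathbb E[D_lWD_{l'}^*]=0\ \text{ if }l\ne l',\qquad \mathbb E[D_lWD_l^*]\ \text{ is complex-linear and diagonal}.\tag{2}$$
Indeed, the second expectation commutes with every $e^{i\phi}\operatorname{diag}(\chi)$.

**Chains.** Let $W$ be a word that does not begin with colour $l$ or end with colour $l'$. If $W$ is empty, assume $l\neq l'$. Write $U_lWU_{l'}^*$ as an alternating product of Fourier factors $F^{\pm1}$ and diagonal factors. Each diagonal factor is a multiplier or some $D_pD_{p'}^*$ with $p\ne p'$.

A *chain* is a consecutive subproduct that begins and ends with a Fourier factor. A chain with at least one diagonal factor has the form
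$$F^{a}D_pW'D_{p'}^*F^{-b},\qquad a,b\in\{0,1\},\tag{3}$$
where $W'$ is a word, and $p\ne p'$ if $W'$ is empty. A chain is *odd* if it has an odd number of Fourier factors. In (3) this means $a+b=1$.

## 3. No spurious eigenvalues

We complexify operators by letting them act on pairs $(w,\bar w)$. Rows and columns are then indexed by *signed sites* $\beta=(a,\pm)$. Write $\bar\beta=(a,\mp)$ and $[\beta]=\pm a\in G$. According to the sign, $d_\beta,x_\beta,\partial_\beta$ denote $d_a,x_a,\partial_z$ or their conjugates.

Let $f_{\beta\gamma}$ be the entry of $\begin{pmatrix}f_0&f_2\\\bar f_2&\bar f_0\end{pmatrix}$ selected by the signs of $\beta$ and $\gamma$. Suppressing the colour, put $\hat f(k)=n^{-1}\sum_\omega f(z_\omega,\xi_\omega)\chi_\omega(k)$. Then
$$f_{(l)}[\beta,\gamma]=d_{\bar\beta}d_\gamma\,\hat f_{\beta\gamma}([\gamma]-[\beta]),\qquad \frac{\partial\hat f(k)}{\partial d_\nu}=\varepsilon x_\nu\,\widehat{\partial_\nu f}(k+[\nu]).\tag{4}$$

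Define the *spike* $K_f$ and the reduced letter by
$$K_f[\beta,\gamma]=\varepsilon^2x_\beta x_{\bar\gamma}\,\mathbb E\,\partial_\beta\partial_{\bar\gamma}f_{\beta\gamma}(Z,\xi),\qquad f^\circ_{(l)}=f_{(l)}-K_f .$$
Gaussian integration by parts extends $K_f$ continuously to all multipliers. We have $K_f=PK_fP$. For a centered scalar multiplier, $K_f=\mathbb E[|Z|^2f]\,P$.

**Proposition 3.**

(a) Let $c$ be centered and band-limited, with $\alpha\sigma^2(c)<1$. Whp the block operator $B=(1_{l\ne l'}P^\perp c_{(l')}P^\perp)_{l,l'}$ has spectral radius less than $1$.

(b) Let $W$ be a fixed nonempty word in centered multipliers, and let $W^\circ$ be the same word in reduced letters. Then $\|PW^\circ P\|\to0$ in probability.

(c) For such a word, $\max_\beta|\mathbb EW[\beta,\beta]|\to0$.

The use of a non-backtracking operator follows Bordenave and Collins [BC]. The difficulty here is that the weights depend on the phases that supply the cancellation.

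*Proof.* By approximation, assume that all multipliers are band-limited.

We estimate expected traces of cyclic products of $2k$ reduced letters and some copies of $P$. The *positions* of such a product are the gaps between consecutive factors. Except at $\iota$ *exempt* positions, the two neighbouring factors are not both $P$ and do not have the same colour.

For (a), take $k=\lceil\log^2n\rceil$ and consider the squared Hilbert–Schmidt norm of a block of $B^k$. Drop the outer projections and expand the inner ones as $I-P$. This gives a signed sum of such traces with $\iota=2$. For (b), use $\operatorname{tr}(PW^\circ PW^{\circ*})$, with $\iota=0$. In both cases there are $N\le4k$ factors. Fix a constant $\sigma_+$ larger than $\sigma(f)$ for every multiplier $f$ involved.

**Step 1: bounds for one factor.** Write $f^\circ_{(l)}[\beta,\gamma]=d_{\bar\beta}d_\gamma H[\beta,\gamma]$, where
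$$H[\beta,\gamma]=\hat f_{\beta\gamma}([\gamma]-[\beta])-K_f[\beta,\gamma]\,d_\beta d_{\bar\gamma}.$$
We regard $H$ as a function of unconstrained complex variables $d$.

There is an event $\Omega$ with $\mathbb P(\Omega^c)\le e^{-\log^4n}$ on which every derivative $\varphi$ of order $j\ge0$ of an entry of $f$ satisfies
$$\big|\hat\varphi(k')-1_{k'=0}\,\mathbb E\varphi(Z,\xi)\big|\le\Lambda^{j+1}\varepsilon\qquad\text{for all }k'\in G.\tag{5}$$
To see this, note that $\hat\varphi(k')$ is $C^{j+1}\|x\|_\infty\varepsilon$-Lipschitz in $\theta$. Its mean over $\theta$ concentrates in $\xi$ by Hoeffding's inequality. Its full mean is $1_{k'=0}\mathbb E\varphi(z_0,\xi)$. Lindeberg replacement of $z_0$ by $Z$ costs $C^{j+1}\|x\|_\infty\varepsilon$. The failure probabilities are summable over all derivatives.

We include in $\Omega$ the same estimate for $|f_0|^2+|f_2|^2$. By Parseval's identity, every row and column of $H$ then has $\ell^2$ norm at most $\sigma_+$. Always, $\|H\|\le C$.

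The Gaussian mean in (5) vanishes for $j=0$ by centering, and for $j=1$ by parity. So (4) shows that, on $\Omega$, a derivative of $H[\beta,\gamma]$ of order $j$ is at most
$$\Lambda^{j+1}\varepsilon^{w(j)},\qquad w(0)=1,\quad w(1)=2,\quad w(j)=j\ \ (j\ge2).\tag{6}$$
For the second derivative in $d_\nu,d_{\nu'}$ there are two better bounds:
$$\begin{cases}\Lambda\varepsilon^3&\text{if }\{\nu,\nu'\}=\{\beta,\bar\gamma\}\text{ and }\beta,\gamma\text{ have different sites},\\ \Lambda\varepsilon^3+\Lambda\varepsilon^2\,1_{[\gamma]-[\beta]+[\nu]+[\nu']=0}&\text{if }\{\nu,\nu'\}\ne\{\beta,\bar\gamma\}.\end{cases}\tag{7}$$
The first holds because the spike cancels the main term.

**Step 2: expansion into diagrams.** For a uniform phase $d$ and $h\in\mathbb Z$, write
$$\frac{\mathbb E\,d^he^{sd+t\bar d}}{\mathbb E\,e^{sd+t\bar d}}=\sum_{p,q\ge0}a^h_{pq}s^pt^q .$$
The left side is analytic and bounded by $4$ for $|s|,|t|\le\frac12$. It follows that $|a^h_{pq}|\le8^{p+q}$. The coefficients vanish unless $q-p=h$, and for $h=0$ the ratio equals $1$. Hence
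$$\mathbb E[d^h\Gamma]=\sum_{p,q}a^h_{pq}\,\mathbb E[\partial_d^p\partial_{\bar d}^q\Gamma]\tag{8}$$
whenever $\Gamma$ is a superposition of polynomials of bounded degree times $e^{sd+t\bar d}$, with $|s|,|t|\le\frac14$. By band-limitation, a product of at most $N$ entries of the matrices $H$ has this form in each variable $d_{l,a}$, with $|s|,|t|\le\Lambda\varepsilon$.

Expand the trace by giving each position a signed site. Positions with the same underlying site form a *vertex*. The factors become the *edges* of a closed walk. At a vertex with site $a$, the explicit phases of colour $l$ multiply to $d_{l,a}^h$; call $h$ the *$l$-charge*. Apply (8) at every vertex and colour, and use the Leibniz rule. A vertex emits derivatives of colour $l$ exactly when its $l$-charge is nonzero. Each such derivative lands on an edge of colour $l$.

A *diagram* records the cyclic product, the partition into vertices, the relative signs within each vertex, and the source, relative sign and target of each derivative. Its *value* is the product of its edge factors, summed over one signed site per vertex, with distinct underlying sites. The expected trace is a sum of expected values of diagrams. The coefficients are bounded by $8$ to the number of derivatives.

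Even off $\Omega$, a $j$th derivative of $H$ is at most $\Lambda(\Lambda\varepsilon)^j$. So the series converges absolutely, and $\Omega^c$ contributes at most $n^{CN}e^{-\log^4n}$, which is negligible. From now on we work on $\Omega$.

**Step 3: power counting.** Give each $P$-edge two dummy derivatives, one from each end. Its entries are at most $\Lambda\varepsilon^2$, in agreement with (6).

Let $m_v$ be the number of positions at the vertex $v$. Let $j_v$ count the derivatives emitted by $v$, and $j_e$ those received by the edge $e$. Put $J=\sum j_v=\sum j_e$. Each vertex sum has $2\varepsilon^{-2}$ terms, so (6) assigns to the diagram the power $\varepsilon^E$, where
$$E=\sum_ew(j_e)-2|V|=\sum_v\Big(m_v-2+\frac{j_v}2\Big)+\sum_e\Big(w(j_e)-1-\frac{j_e}2\Big).\tag{9}$$

Every edge term is nonnegative, and it is at least $j_e/6$ unless $j_e=2$. Consider a vertex with $m_v=1$ whose position is not exempt. Each of its two edge ends forces a derivative, so $j_v\ge2$. Thus every vertex without an exempt position contributes a nonnegative term.

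This already proves (c). Omit the spike from $H$, which does not affect (6). Take one exempt position, whose signed site is fixed. Its vertex is not summed, so every diagram carries the power $\varepsilon^{E+2}$, with $E+2\ge\max(1,J-2N)$. For fixed $N$, the sum of all diagrams is at most $\Lambda\varepsilon$.

For (a) and (b), call a vertex *regular* if it has no exempt position and its type $(m_v,j_v)$ is $(2,0)$ or $(1,2)$. An edge *involves* its endpoints and the sources of its derivatives. An edge is *simple* if it is not a loop and has no parallel edge. Define:

- $r_1=\sum_{v\text{ irregular}}(m_v+j_v)+\sum_{e:\,j_e\ne2}j_e$;
- $r_2$, the number of coloured edges with $j_e=2$ that involve only regular vertices;
- $r_3$, the number of simple edges with $j_e=0$ that join two regular vertices of type $(2,0)$.

Put $r=r_1+r_2+r_3$. From (9),
$$E\ge r_1/10-2\iota.\tag{10}$$
At most $2r_1$ edges involve an irregular vertex, so there are at most $5r_1+2r_2$ true derivatives. A regular vertex that emits a dummy derivative also emits a true one. Hence $J\le Cr$. Also $r\ge1$, since there is an exempt position or a $P$-edge.

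**Step 4: counting diagrams.** Mark every vertex that is not regular of type $(2,0)$. Also mark the endpoints of all simple edges and of all edges with $j_e>0$. The marked vertices contain at most $Cr$ positions, and there is at least one marked vertex.

An unmarked vertex has degree four and meets no simple edge. By connectedness, the unmarked vertices therefore form at most $Cr$ paths of double edges, each possibly ending in a loop. Such a path has at most one vertex where the walk turns back, counting a loop as a turn. Otherwise the walk could not reach the edges between two turning vertices. Mark the turning vertices too.

The remaining vertices form at most $Cr$ *corridors*, each traversed exactly twice from end to end. The partition is determined by the marked positions, their partition, and the pairing and relative directions of the stretches between them. These data have at most $N^{Cr}$ possibilities. The same bound covers the derivatives, the locations of the $P$-edges, the relative signs at marked vertices, and the colours of edges touching marked vertices.

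At a corridor vertex all charges vanish, so each colour occurs an even number of times. Let $(l,l')$ be the colours of the two strands on one side of it.

- If $l=l'$, the two colours on the other side are equal and differ from $l$. This gives $\alpha$ choices.
- If $l\ne l'$, the colours on the other side must be $(l',l)$.

In both cases, vanishing charge determines the relative sign of the two visits. There are at most $k$ corridor vertices. So the number of diagrams with a given $r$ is at most
$$N^{Cr}\alpha^k.\tag{11}$$

**Step 5: the value of a diagram.** Bound every edge touching a marked vertex by (6). Consider a corridor with $p$ vertices. By Cauchy–Schwarz and the row and column bounds, its $p-1$ internal double edges sum to at most $2n\sigma_+^{2(p-1)}$. This is the same power of $n$ as in (9). All but $Cr$ edges are internal to corridors. So the value is at most
$$\Lambda^{Cr}\sigma_+^{2k}\varepsilon^E.\tag{12}$$
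We improve (12) in two ways.

*A gain from $r_2$.* A regular vertex is involved in at most four edges. We can therefore select $r_2/13$ of the edges counted by $r_2$, involving pairwise disjoint sets of vertices.

The two derivatives on a selected edge come from distinct vertices of type $(1,2)$, because such a vertex emits at most one derivative of each colour. If these two vertices are the endpoints of the edge, their charges force $\{\nu,\nu'\}=\{\beta,\bar\gamma\}$, and the first line of (7) applies. Otherwise one of them occurs exactly once, with coefficient $\pm1$, in the relation in the second line of (7). Averaging over its site replaces the indicator by $\varepsilon^2$.

In both cases the selected edge gains a factor $\Lambda\varepsilon$.

*A gain from $r_3$.* Select $p\ge r_3/25$ disjoint edges counted by $r_3$, such that no other edge joins two of their endpoints. This is possible because these endpoints have degree four. Fix the signed sites of all other vertices.

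The $2p$ selected vertices emit no derivatives. So every factor other than the selected edges depends on at most one of them. To enforce distinctness, label the elements of $G$ independently and uniformly by $1,\dots,2p$. Then
$$1\{a_1,\dots,a_{2p}\text{ distinct}\}=(2p)^{2p}\,\mathbb E\prod_i1\{a_i\text{ has label }i\}.$$
For a fixed labelling, the sum over the selected vertices factors into $p$ bilinear forms. Each satisfies
$$\Big|\sum_{\beta,\gamma}u(\beta)H[\beta,\gamma]u'(\gamma)\Big|\le Cn\|u\|_\infty\|u'\|_\infty .$$
In (12) the corresponding factor was $n^2\varepsilon$ rather than $n$. So each selected edge gains a factor $\Lambda\varepsilon$.

**Step 6: conclusion.** Use the better of the two gains, together with (10) and (11). The total over all diagrams is at most
$$(\alpha\sigma_+^2)^k\,\varepsilon^{-2\iota}\sum_{r\ge1}\big(\Lambda\varepsilon^{1/50}\big)^r=o\big(n^\iota(\alpha\sigma_+^2)^k\big).$$
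With $\iota=0$ and $k$ fixed, this proves (b). For (a), choose $\sigma_+$ with $\alpha\sigma_+^2<1$. Then $\mathbb E\|B^k\|_{\rm HS}^2\to0$, which proves (a). ∎

**Corollary 4.** Let $c$ be a centered symmetric multiplier with $\alpha\sigma^2(c)<1$ and $I+c\succeq c_0I$. Then, as quadratic forms on $x^\perp$,
$$\sum_l(I+c_{(l)})^{-1}\succeq(\alpha-o_{\mathbb P}(1))I .$$

*Proof.* We may assume that $c$ is band-limited. Put $c_l'=P^\perp c_{(l)}P^\perp$. For $0\le t\le1$, consider $\mathcal H_t=\sum_l(I+tc_l')^{-1}-\alpha I$ on $x^\perp$.

Suppose $\mathcal H_tu=0$ with $u\neq0$, and put $v_l=(I+tc_l')^{-1}u$. Then
$$t\sum_{l'\ne l}c'_{l'}v_{l'}=\sum_{l'\ne l}(u-v_{l'})=v_l .$$
So $1/t$ is an eigenvalue of $B$, which whp is impossible. Since $\mathcal H_0=I$, it follows that $\mathcal H_1\succ0$. Finally, for a positive operator, the compression of the inverse dominates the inverse of the compression. ∎

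## 4. Proof of Theorem 2

Put
$$S_n(\lambda)=\inf_{\langle\hat x,u\rangle=1}\langle u,(\lambda-M)u\rangle,\qquad s=\frac{1-\alpha\kappa}{g(1+\kappa)} .$$
We first prove that, for every $\zeta\in\mathcal I$,
$$\lambda(\zeta)-M\succeq c_0I\ \text{ on }x^\perp\text{ whp},\qquad S_n(\lambda(\zeta))\to s(\zeta)\ \text{ in probability}.\tag{13}$$

**Continuous weights.** Suppose that $t(z,\xi)=\mathcal T(\mathcal Q(|z|,\xi))$ is a multiplier. Then
$$g(\lambda-M)=\sum_l(I+c_{(l)})^{-1}-\alpha I .$$
Corollary 4, applied at a slightly smaller $\zeta$, gives the first claim in (13).

Let $V,V'$ be nonempty words in the letters $c^\circ_{(l')}$ that do not begin with colour $l$. Write $c_{(l)}^2=\sigma^2I+(c^2-\sigma^2)^\circ_{(l)}+\text{const}\cdot P$. Proposition 3(b) gives
$$\langle c^\circ_{(l)}V\hat x,\,c^\circ_{(l)}V'\hat x\rangle=\sigma^2\langle V\hat x,V'\hat x\rangle+o_{\mathbb P}(1).$$
It also shows that words with different first colours give asymptotically orthogonal vectors. By induction, so do any two distinct words of the same length.

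Let $e_l^j$ be the sum of $V\hat x$ over all such words $V$ of length $j$ that begin with colour $l$. It follows that
$$\|e_l^j\|^2\le C(\alpha\sigma^2)^{j-1}+o_{\mathbb P}(1),\qquad\langle\hat x,e_l^j\rangle\to0 .$$
Fix $k$ and set
$$m_l=\sum_{j=1}^ke_l^j,\qquad v_l=\hat x+\sum_{l'\ne l}m_{l'},\qquad u=(1+\kappa)\hat x+\sum_lm_l .$$
Then $(I+c_{(l)})v_l=u+e_l^{k+1}+o_{\mathbb P}(1)$ and $\sum_lv_l=\alpha u+(1-\alpha\kappa)\hat x$. Hence
$$g(\lambda-M)u=(1-\alpha\kappa)\hat x+O\big((\alpha\sigma^2)^{k/2}\big)+o_{\mathbb P}(1).$$
By positivity on $x^\perp$, the minimizer defining $S_n$ is within the same error of $u/(1+\kappa)$. Letting $k\to\infty$ proves (13).

**Admissible weights.** For each $\eta>0$ there are uniformly bounded scalar multipliers $t^-\le t\le t^+$ with $\mathbb E(t^+-t^-)\le\eta$ and $t^+\le T_{\max}+\eta$. To construct them, take the Lipschitz envelopes of $t$ in $z$, with a large constant. Make them constant for large $|z|$. Then round the resulting totally bounded families, indexed by $\xi$, to finitely many functions.

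Both $M$ and $S_n$ are monotone in $t$. Since $\lambda'(\zeta)>0$, the functions $\lambda^\pm$ associated with $t^\pm$ take the value $\lambda(\zeta)$ at points $\zeta^\pm$ that tend to $\zeta$ as $\eta\to0$. So (13) holds for $t$. Interlacing now gives $\lambda_2\le\lambda_0+o_{\mathbb P}(1)$.

**Part 1.** We have $s=L/\mathbb E\frac{|Z|^2}{\zeta-T}-\alpha/g$. Differentiating gives
$$\frac{ds}{d\lambda}=\frac1\rho\ge1 .$$
So $s$ has at most one zero in $\mathcal I$, and it is positive on $\mathcal I$ if it has none.

The function $S_n$ is concave. Its derivative is the squared norm of the minimizer. If $s(\zeta_*)=0$, then whp $S_n$ has a zero near $\lambda(\zeta_*)$. That zero is $\lambda_1$, and the minimizer there is a leading eigenvector. So the overlap equals $1/S_n'(\lambda_1)$. By concavity and (13), this converges to $\rho(\zeta_*)$.

**Part 2.** Now $s>0$ on $\mathcal I$, so $\lambda_1\le\lambda_0+o_{\mathbb P}(1)$.

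For the lower bound, note that normalized traces of nonempty centered words tend to zero in probability. This follows from Proposition 3(c), concentration in $\theta$, and bounded differences in $\xi$. So the summands of $M$ are asymptotically free. The approximation by $t^\pm$ in normalized trace norm extends this to admissible weights. Hence the spectral distribution of $M$ converges to $\mu^{\boxplus L}$, where $\mu$ is the law of $T$.

Let $e$ be the right edge of $\mu^{\boxplus L}$, and let $\mathcal G$ be its Cauchy transform. Subordination [BB] states that $\mathcal G=g\circ\omega$ on the upper half-plane, with $\omega(\lambda)=(\lambda+\alpha/\mathcal G(\lambda))/L$. On $(e,\infty)$ the function $\omega$ is real-analytic, with $\omega'\ge1$. By Stieltjes inversion, $\mu$ has no mass on the half-line $\omega((e,\infty))$. So every number larger than $e$ equals $\lambda(\zeta)$ for some $\zeta>T_{\max}$. Thus $e\ge\lambda_0$, and $\lambda_1\to\lambda_0$.

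Testing $S_n$ on a multiple of $u_1$ gives, for each $\zeta\in\mathcal I$,
$$\text{overlap}\le\frac{\lambda(\zeta)-\lambda_0}{s(\zeta)}+o_{\mathbb P}(1)\le\rho(\zeta)+o_{\mathbb P}(1).\tag{14}$$
The second inequality holds because $s$ is positive and concave in $\lambda$.

The function $g$ is bounded on $\mathcal I$. Otherwise $1+c\to0$ off the event $\{T=T_{\max}\}$ as $\zeta\downarrow\zeta_0$, while $\mathbb E(1+c)=1$ and $\mathbb E(1+c)^2<L/\alpha$. Cauchy–Schwarz would then give $\mathbb P(T=T_{\max})\ge\alpha/L$, which is excluded.

So if $\sup_{\mathcal I}\kappa<1/\alpha$, then $s$ is bounded away from zero. Letting $\zeta\downarrow\zeta_0$ in (14) shows that the overlap tends to zero.

**Part 3.** Put
$$h(\tau)=\mathbb E\frac m{m+\tau},\qquad \Psi(\tau)=\frac1{h(\tau)}-\tau .$$
Since $m>0$ and $\mathbb Em=1$, Cauchy–Schwarz shows that $\Psi$ increases from $1$ to $\mathbb Em^2$. It increases strictly unless $m\equiv1$.

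For $\zeta\in\mathcal I$, the definitions give
$$\mathbb E\,m(1+c)=1+\kappa,\qquad \mathbb E(1+c)^2(m+\tau)=(1+\kappa)^2+L\tau/\alpha .$$
By Cauchy–Schwarz, $\rho\le\mathbb E\frac{m^2}{m+\tau}=1-\tau h(\tau)$. Equivalently,
$$\Psi(\tau)\ge\alpha(1+\kappa)^2/L .$$
At $\kappa=1/\alpha$ the right side is $L/\alpha$. So $\tau\ge\tau_*$ and $\rho\le\rho_*$. The only case not covered by parts 1 and 2 is that $\kappa(\zeta_j)\uparrow1/\alpha$ along a sequence in $\mathcal I$. There the same inequality gives $\limsup\rho(\zeta_j)\le\rho_*$, and (14) applies.

For $T=1-1/m$, take $\zeta=1+1/\tau_*$. Then $1+c=m/(h(\tau_*)(m+\tau_*))$, so $1+\kappa=\Psi(\tau_*)=L/\alpha$. Also
$$\mathbb E(1+c)^2(m+\tau_*)=\frac{1+\kappa}{h(\tau_*)} ,$$
which rearranges to $\mathbb E\,mc^2-\kappa^2=\tau_*(1/\alpha-\sigma^2)$. The left side is positive. So $\zeta\in\mathcal I$, $\tau=\tau_*$ and $\rho=\rho_*$. This simple zero of $s$ persists under truncation, by dominated convergence. ∎

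## 5. State evolution for a growing number of steps

From now on $L=3$ and there is no noise. Put $\ell=\log\log n$.

**Proposition 5.** Fix $C_0\ge2$, and let $t_*\le\ell^{C_0}$ and $K_0=\exp(\ell^{C_0})$. For $0\le t\le t_*$, let $h_t:\mathbb C^2\to\mathbb C$ be smooth and *equivariant*, meaning that $h_t(e^{i\phi}z,e^{i\phi}q)=e^{i\phi}h_t(z,q)$. Define
$$\tau_0=0,\qquad \tau_{t+1}=2\,\mathbb E|h_t(Z,Q_t)|^2,$$
where $Q_t\sim\mathcal{CN}(0,\tau_t)$ is independent of $Z$. Assume that:

- $\tau_t\le2$ and $\mathbb E\,\partial_zh_t(Z,Q_t)=\mathbb E\,\partial_qh_t(Z,Q_t)=0$;
- the derivatives of $h_t$ of orders $0$ to $4$ are bounded by $K_0(1+|z|)^2(1+|q|)$;
- its first derivatives in $q$ are bounded by $K_0(1+|z|)^2$.

Define $w_l^0=0$ and
$$q_l^t=U_lw_l^t,\qquad m_l^t=U_l^*h_t(z_l,q_l^t),\qquad w_l^{t+1}=\sum_{l'\ne l}m_{l'}^t .$$
Then the Gram matrix of $\varepsilon(x,m_1^t,m_2^t,m_3^t)$ is within $n^{-1/4+o(1)}$, in $L^2$, of
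$$\operatorname{diag}\big(1,\tfrac12\tau_{t+1},\tfrac12\tau_{t+1},\tfrac12\tau_{t+1}\big).$$

*Proof.* Write $K$ for quantities of size $\exp(\ell^{O(1)})=n^{o(1)}$. Call a random variable *moderate* if its $L^p$ norm is at most $(K_0p)^{\operatorname{poly}(t_*)}$ for all $p\ge2$. A moderate variable is at most $K$ outside an event of probability $e^{-\log^2n}$.

The substitution of Section 2 leaves all $w_l^t$ and $m_l^t$ unchanged, and acts on $q_l^t$ as it does on $z_l$. So (2) applies below. Also, the law of $(z_{l,\omega},q^t_{l,\omega})$ is phase-invariant and does not depend on $\omega$.

**Step 1: a priori bounds.** Let $B_t\ge1$ bound the sup norms of $z_l,w_l^s,q_l^s,m_l^{s-1}$ for $s\le t$, and also the operator norms of their derivatives in $\theta$.

The vector $F^*h_t(z_l,q_l^t)$ has derivative of norm at most $CK_0^2(1+\|z_l\|_\infty)^2B_t$. Its entries have mean zero by phase symmetry, so (1) bounds its sup norm. This bounds $m_l^t$, $w_l^{t+1}$ and their derivatives. The same argument then bounds $q_l^{t+1}$. Thus, for $p\ge\log n$,
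$$\|B_{t+1}\|_{L^p}\le(K_0p)^C\|B_t\|_{L^{2p}} .$$
So all $B_t$ are moderate. The constants $K$ in the recursions below come from this bound and are the same at every step.

**Step 2: small entries.** In this proof, a *centered letter* is $U_l^*YU_l$ with
$$Y=\operatorname{diag}f(z_l,q_l^s)-\mathbb E\operatorname{diag}f(z_l,q_l^s).$$
Here $f$ takes values in real-linear maps of $\mathbb C$ and transforms under rotations as a multiplier does. We assume that $f$ and its first derivatives are bounded by $CK_0(1+|z|+|q|)^6$.

The norms of $Y$ and of its derivative in $\theta$ are moderate. By (1), the largest entry of $\sqrt n\,F^*YF$ is moderate.

The largest entry of $\sqrt n\,X$ is also moderate for every odd chain $X$ of length $O(t_*)$ built from such letters. Indeed, (2) and (3) bound the entries of $\mathbb EX$ by $K\varepsilon$. A diagonal factor splits $X$ as $X'YX''$. Its contribution to $|\nabla X_{ab}|$ is at most a moderate multiple of
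$$\Big(\sum_c|X'_{ac}|^2|X''_{cb}|^2\Big)^{1/2}.$$
One of $X',X''$ is a shorter odd chain, and the other has moderate operator norm. Induction on the length, using (1), proves the claim.

**Step 3: small diagonal blocks.** For a nonempty word $W$ of length $O(t_*)$ in centered letters, put $e(W)^2=n^{-1}\mathbb E\sum_a\|W_{aa}\|_{\rm HS}^2$. We claim that
$$e(W)\le Kn^{-1/4}.\tag{15}$$

Write $W=W_1W_2$, where $W_1$ is the first letter and has colour $l$. Let $\Delta$ be the transpose of the block-diagonal part of $W$. Let $E_b$ be the projection onto coordinate $b$, and put $\partial_b=\partial/\partial\theta_{l,b}$. Then $\partial_bU_l=U_l\,iE_b$. With the real trace,
$$0=\frac1n\sum_b\mathbb E\,\partial_b\operatorname{tr}\big(\Delta W_1(-iE_b)W_2\big).$$
When the derivative hits the factor $U_l$ of $W_1$, we obtain $e(W)^2$. The other terms are of four kinds.

- It hits the factor $U_l^*$ of $W_1$. The term contains $(W_1)_{bb}$, so it is at most $K\varepsilon$.
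- It hits an explicit $U_l$ or $U_l^*$ in $W_2$. The term is at most $Cn^{-1}\mathbb E\sum_b|W'_{bb}|\,|(W''\Delta W_1)_{bb}|$, where $W_2=W'W''$. The word $W'$ is nonempty, because $W_2$ does not begin with colour $l$. So the term is at most $K(e(W')e(W)+\varepsilon)$.
- It hits $\Delta$. The term is at most $Cn^{-1}\mathbb E\sum_{a,b}|\partial_b\Delta_a|\,|(W_1)_{ab}|\,|(W_2)_{ba}|$. The entries of $W_1$ are moderate multiples of $\varepsilon$. The other two arrays have moderate operator norm, and hence Hilbert–Schmidt norm at most a moderate multiple of $\sqrt n$. So the term is at most $K\varepsilon$.
- It hits a multiplier $Y$. The term is at most $Cn^{-1}\mathbb E\sum_{b,\omega}|\partial_bY_\omega|\,|X'_{b\omega}|\,|X''_{\omega b}|$. Here $X'$ is the part of $W$ between $E_b$ and $Y$, and $X''$ is the rest of the cyclic product. Up to phases and transposition, $X'$ is an odd chain. As in the previous case, the term is at most $K\varepsilon$.

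Hence $e(W)\le K\max_{W'}e(W')+Kn^{-1/4}$, with the maximum over shorter nonempty words. This proves (15).

**Step 4: derivatives of the iterates.** By the chain rule and induction on $t$,
$$\frac{\partial m_l^t}{\partial\theta_{j,a}}=-1_{l=j}\,i\,m_{l,a}^t\,e_a+\sum W(\upsilon_ae_a).\tag{16}$$
The sum is over at most $C^{t+1}$ pairs $(W,\upsilon)$, which do not depend on $a$. Each $\upsilon$ is $\pm i$ times $x$ or an earlier iterate. Each $W$ is a nonempty word beginning with colour $l$. Its multipliers are the real Jacobians $D_zh_s$ and $D_qh_s$, with $s\le t$.

Let $\delta_t$ be the supremum of
$$\big|\mathbb E\psi(z_{l,\omega},q_{l,\omega}^s)-\mathbb E\psi(Z,Q_s)\big|$$
over $s\le t$, over $l$, and over real phase-invariant $\psi$ whose derivatives of orders $0$ to $3$ are bounded by $(1+|z|+|q|)^6$.

The antilinear parts of the Jacobians have mean zero by symmetry. Their linear parts have mean $O(K_0\delta_t)$ by hypothesis. Centering them and using (15), we get for every word in (16)
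$$e(W)\le\eta_t:=K(\delta_t+n^{-1/4}).$$

**Step 5: Gaussian approximation.** Apply $n^{-1}\sum_a\mathbb E\,\partial/\partial\theta_{l,a}$ to $\bar m^t_{l,a}m^t_{l',a}$, with $l\ne l'$. The result is zero, so (16) gives $n^{-1}\mathbb E\langle m_l^t,m_{l'}^t\rangle=O(K\eta_t)$.

The expected Gram entries $\mathbb E|h_t|^2$ and $\mathbb E\bar zh_t$ are within $K\delta_t$ of their Gaussian values. These values are $\tau_{t+1}/2$ and $0$. By (1), all Gram entries fluctuate by at most $K\varepsilon$. So the Gram matrix at time $t$ has error $O(K\eta_t)$.

It remains to bound $\delta_{t+1}$. Let $\varphi:\mathbb C^2\to\mathbb C$ be equivariant, with derivatives up to order two bounded by $C(1+|z|+|q|)^6$. Apply the same operation to
$$\bar u_a\big(U_l^*\varphi(z_l,q_l^{t+1})\big)_a,\qquad u\in\{x,w_l^{t+1}\}.$$
Write $U_l^*(D_z\varphi)U_l$ and $U_l^*(D_q\varphi)U_l$ as scalars plus centered letters. By (16), the derivative of $w_l^{t+1}$ contains only nonempty words that do not begin with colour $l$. So all terms but three contain a diagonal block of a nonempty word. The three remaining terms give
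$$\mathbb E\frac{\langle U_lu,\varphi\rangle}n=\mathbb E\frac{\langle u,x\rangle}n\,\mathbb E\partial_z\varphi+\mathbb E\frac{\langle u,w_l^{t+1}\rangle}n\,\mathbb E\partial_q\varphi+O(K\eta_t).$$
Inserting the Gram estimates, we find that $V=(z_{l,\omega},q_{l,\omega}^{t+1})$ satisfies the approximate Stein identities
$$\mathbb E\,\bar z\varphi=\mathbb E\,\partial_z\varphi+O(K\eta_t),\qquad\mathbb E\,\bar q\varphi=\tau_{t+1}\mathbb E\,\partial_q\varphi+O(K\eta_t).$$

Let $V'=(Z,Q_{t+1})$ be independent of $V$. Apply these identities to the conjugate derivatives of $\psi$, evaluated at $\sqrt s\,V+\sqrt{1-s}\,V'$ and averaged over $V'$. Together with Gaussian integration by parts in $V'$, they give
$$\frac d{ds}\,\mathbb E\psi\big(\sqrt s\,V+\sqrt{1-s}\,V'\big)=O(K\eta_t/\sqrt s).$$
Hence $\delta_{t+1}\le K(\delta_t+n^{-1/4})$. The same argument with $w^0=0$ gives $\delta_0\le Kn^{-1/4}$. Since $K^{t_*}=n^{o(1)}$, the proposition follows. ∎

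## 6. Local growth for three masks

Let $\|X\|_{[s]}$ be the largest operator norm of a submatrix of $X$ with at most $s$ rows and $s$ columns.

**Lemma 6.** Let $X$ be a fixed chain with at least one diagonal factor, whose multipliers are centered and Lipschitz. There is $C$ such that $\|X\|_{[s]}\to0$ in probability for $s=n/(\log n)^C$.

*Proof.* By (2), (3) and Proposition 3(c), $\|\mathbb EX\|\to0$. Each diagonal factor $Y$ is bounded, and is $\Lambda$-Lipschitz in $\theta$ for the Hilbert–Schmidt norm. For $s$-sparse unit vectors $u,u'$, put $\Gamma=\operatorname{Re}\langle u,Xu'\rangle$. We use induction on the number of diagonal factors.

*One factor.* We chain as in [RV]. The process $\Gamma-\mathbb E\Gamma$ has subgaussian increments for the metric
$$\Lambda\big(\|F^{\pm1}(u-\tilde u)\|_\infty+\|F^{\pm1}(u'-\tilde u')\|_\infty\big).$$
In the norm $\|F^{\pm1}\cdot\|_\infty$, the $s$-sparse unit vectors have entropy at most $Cs\log^2n/(nr^2)$ at scale $r$, by Maurey's sampling argument. They also have entropy at most $Cs\log(n/r)$, by volume. Dudley's inequality bounds the expected supremum by $\Lambda\sqrt{s/n}\,\log^2n$. This tends to zero when $C$ is large.

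*At least two factors.* Fix $\eta>0$. By induction there is $s'=n/(\log n)^{C'}$ such that the following event $\Omega'$ holds whp: every proper subchain with a diagonal factor has $\|\cdot\|_{[s']}\le\eta$.

Let $s\le s'$ and $\theta,\theta'\in\Omega'$. Telescope over the diagonal factors:
$$X(\theta)-X(\theta')=\sum X'(\theta)\big(Y(\theta)-Y(\theta')\big)X''(\theta').$$
In each term, $X'$ or $X''$ contains a diagonal factor. So one of the vectors $X'(\theta)^*u$ and $X''(\theta')u'$ has norm at most $\eta$ on its $s'$ largest coordinates. Its other entries are at most $C\eta/\sqrt{s'}$. Therefore
$$|\Gamma(\theta)-\Gamma(\theta')|\le C\eta\big(1+\Lambda\|\theta-\theta'\|/\sqrt{s'}\big).$$

By concentration on the torus, the part of $\Omega'$ on which $\Gamma$ differs by more than $C\eta$ from its median on $\Omega'$ has probability at most $Ce^{-s'/\Lambda}$. Since $\Gamma$ is bounded and $\mathbb E\Gamma\to0$, this median is $O(\eta)$.

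Take $s=s'/(\Lambda\log^2n)$. A union bound over $\frac14$-nets, of size $e^{Cs\log n}$, gives $\|X\|_{[s]}\le C\eta$ whp. ∎

**Proposition 7.** There is a power $\Lambda_0$ of $\log n$ such that whp, for all $v$ with $\operatorname{Im}\langle x,v\rangle=0$,
$$\Phi(v):=\sum_{l=1}^3\big\|\operatorname{Re}(\bar z_l\odot U_lv)\big\|_1\ge\frac{\sqrt n\,\|v\|}{\Lambda_0},$$
where $\odot$ is the entrywise product.

*Proof.* Write $v=tx+v'$ with $t$ real and $v'\in x^\perp$. Summing the entries without absolute values gives $\Phi(v)\ge3|t|n=\Phi(tx)$. Hence $\Phi(v')\le2\Phi(v)$, and it suffices to treat $v\in x^\perp$.

Choose a smooth $\psi$, compactly supported in $(0,\infty)$, with $0\le\psi\le\frac52$ and $\mathbb E\psi(|Z|)=2$. Define the symmetric multipliers
$$N(z)w=\psi(|z|)\,\frac{z\operatorname{Re}(\bar zw)}{|z|^2},\qquad R=I-N .$$
Then $R$ is centered, and $\sigma^2(R)=\frac12\mathbb E\psi^2-1\le\frac32$.

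*An $\ell^2$ bound.* Corollary 4 applies to $c=0.55R$, because $2\sigma^2(c)<1$ and $I+c\succeq0.175\,I$. We have $(I+c)^{-1}\preceq I/1.55+CN$, and $3/1.55<2$. So whp $\sum_lN_{(l)}\succeq c_0I$ on $x^\perp$.

Put $w_l=N(z_l)U_lv$. Then
$$c_0\|v\|\le\sum_l\|w_l\|,\qquad \|w_l\|_1\le C\Phi(v).$$
Let $S_l$ index the $s$ largest entries of $w_l$. The part of $w_l$ off $S_l$ has norm at most $C\Phi(v)/\sqrt s$. Hence
$$c_0\|v\|\le\frac52\sum_l\|(U_lv)_{S_l}\|+\frac{C\Phi(v)}{\sqrt s}.\tag{17}$$

*The mass on $S_l$.* Fix $k$. Let $\overline W$ be the average of the $2^k$ words $R_{(l_1)}\cdots R_{(l_k)}$ with $l_1\ne l$. Take $s=n/(\log n)^C$, with $C$ so large that Lemma 6 applies to the finitely many chains below. Let $u$ be a unit vector supported on $S_l$.

For two such words $W,W'$, expand $WW'^*$ using $R^2=\sigma^2(R)+(R^2-\sigma^2(R))$. The result is $1_{W=W'}\sigma^{2k}(R)I$ plus a combination of nonempty centered words whose first and last colours differ from $l$. Lemma 6 gives
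$$\|\overline W^*U_l^*u\|^2\le2^{-k}\sigma^{2k}(R)+o_{\mathbb P}(1)\le(3/4)^k+o_{\mathbb P}(1).$$

On the other hand,
$$v-R_{(l_1)}\cdots R_{(l_k)}v=\sum_{j=1}^kR_{(l_1)}\cdots R_{(l_{j-1})}U_{l_j}^*w_{l_j}.$$
Pair this identity with $U_l^*u$, and split each $w_{l_j}$ into its parts on and off $S_{l_j}$. By Lemma 6, the first parts contribute $o_{\mathbb P}(1)\|v\|$. Averaging over the words gives, uniformly in $v$,
$$\|(U_lv)_{S_l}\|\le\big((3/4)^{k/2}+o_{\mathbb P}(1)\big)\|v\|+C_k\Phi(v)/\sqrt s .$$
For large $k$, substitution into (17) gives $\|v\|\le C\Phi(v)/\sqrt s$. ∎

## 7. The algorithm and the proof of Theorem 1

The data determine $\|x\|$, so we may normalize $\|x\|^2=n$. Put
$$c(y)=\tfrac32-\tfrac94e^{-y/2}.$$
Then $\frac14\le1+c\le\frac52$. For $y=|Z|^2$, direct integration gives
$$\mathbb Ec=0,\qquad\mathbb E\,yc=\tfrac12,\qquad\mathbb Ec^2=\tfrac9{32},\qquad\mathbb E\,yc^2=\tfrac{33}{64}.\tag{18}$$

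For $\tau>0$ and $p\in\mathbb C$, write $\hat z=p/(1+\tau)$ and $\nu=\tau/(1+\tau)$. Define
$$\varphi_\tau(y,p)=\frac{\hat z\,(y-|\hat z|^2-\nu)}{2|\hat z|^2+\nu},\qquad b_\tau=\mathbb E\frac{|\hat z|^2}{2|\hat z|^2+\nu},\qquad g_\tau=\frac12\Big(\hat z+\frac{\varphi_\tau}{b_\tau}\Big),$$
where the expectation is over $p\sim\mathcal{CN}(0,1+\tau)$. The scalars $\tau$ and $b_\tau$ used below do not depend on the data.

**Algorithm.**

1. *Spectral initialization.* Compute a leading eigenvector $u$ of $M=-\sum_l(I+c_{(l)})^{-1}$, scaled so that $\|u\|^2=57n/14$. Set $v_l=(I+c_{(l)})^{-1}u$ and $\tau=17/14$.
2. *Message passing.* Repeat $\lceil\ell^2\rceil$ times, updating all $v_l$ simultaneously:
$$v_l\leftarrow\sum_{l'\ne l}U_{l'}^*\,g_\tau(y_{l'},U_{l'}v_{l'}),\qquad\tau\leftarrow\frac{\nu(1-b_\tau)}{2b_\tau}.$$
3. *Refinement.* Starting from $u=v_1$, iterate $u\leftarrow u-\mathcal L(u)\gamma/\|\gamma\|^2$ while $\mathcal L(u)>0$, where
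$$\mathcal L(u)=\sum_l\big\||U_lu|^2-y_l\big\|_1,\qquad\gamma=2\sum_lU_l^*\big(\operatorname{sign}(|U_lu|^2-y_l)\odot U_lu\big).$$

Stage 2 is a form of vector approximate message passing [SRF]. Stage 3 is Polyak's subgradient method, analysed for phase retrieval in [DDP]. We compare the eigenvector with an auxiliary iteration that starts from the signal, following an idea of [MV].

**Stage 1.** Take $\mathcal T=-1/(1+c)$. By (18), Theorem 2(1) applies with $\zeta_*=0$. So $\lambda_1(M)\to-2$, and whp there is a spectral gap of constant size. Consequently $\lceil\log^2n\rceil$ power iterations on $M+12I$, from a random start, find the eigenvector to accuracy $1/n$ whp.

On triples of vectors, define $(\mathcal Bv)_l=\sum_{l'\ne l}c_{(l')}v_{l'}$. Let $\mathbf x=(x,x,x)$ and $\mathbf e=\mathcal B\mathbf x-\mathbf x$. Run Proposition 5 with
$$h_0=a\big(c(|z|^2)-\tfrac12\big)z,\quad a=\tfrac4{\sqrt7},\qquad h_t=c(|z|^2)(z+q)-\tfrac z2\quad(t\ge1).$$
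By (18), its hypotheses hold, $\tau_1=17/14$, and $\tau_{t+1}=\frac{17}{32}+\frac9{16}\tau_t$. So $\tau_t=17/14$ for all $t\ge1$.

The triples $\tilde v^t=\mathbf x+w^t$ satisfy $\tilde v^1=\mathbf x+a\mathbf e$ and $\tilde v^{t+1}=\mathcal B\tilde v^t$. Hence
$$\mathcal B\tilde v^t-\tilde v^t=(1-a)\mathcal B^{t-1}\mathbf e+a\mathcal B^t\mathbf e .$$
The triples $\mathcal B^t\mathbf e$ form a second run of Proposition 5, with first function $h_0/a$ and later functions $c(|z|^2)q$. Its variances decrease by the factor $9/16$ at each step.

Put $t_1=\lceil\ell^5\rceil$ and $\tilde v=\tilde v^{t_1}$. Write $\approx$ for equality whp up to an error of norm at most $\sqrt n\,e^{-c_0\ell^5}$. Then $\mathcal B\tilde v\approx\tilde v$. For $\tilde u=\sum_lc_{(l)}\tilde v_l$, this implies
$$(I+c_{(l)})\tilde v_l\approx\tilde u,\qquad\sum_l\tilde v_l\approx2\tilde u,\qquad M\tilde u\approx-2\tilde u .$$
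Also $\tilde u=\frac32x+\sum_lm_l^{t_1}$. By Proposition 5, whp
$$\|\tilde u\|^2/n=\tfrac94+\tfrac32\cdot\tfrac{17}{14}+O(n^{-1/5})=\tfrac{57}{14}+O(n^{-1/5}).$$
The spectral gap now shows that $u\approx\tilde u$ after a choice of global phase. So the output of Stage 1 satisfies $v_l\approx\tilde v_l$. The later stages commute with the global phase.

**Stage 2.** Let $p=Z+Q$, where $Q\sim\mathcal{CN}(0,\tau)$ is independent of $Z$. The residual $r=Z-\hat z$ is $\mathcal{CN}(0,\nu)$ and independent of $p$. Given $p$, the quantity $\Delta=|Z|^2-|\hat z|^2-\nu$ satisfies
$$\mathbb E\Delta=0,\qquad\mathbb E\,\bar r\Delta=\nu\bar{\hat z},\qquad\mathbb E\Delta^2=\nu(2|\hat z|^2+\nu).$$
Thus $\mathbb E\,\bar p\varphi_\tau=0$ and $\mathbb E\,\bar r\varphi_\tau=\mathbb E|\varphi_\tau|^2=\nu b_\tau$.

It follows that
$$h(z,q)=g_\tau(|z|^2,z+q)-\tfrac z2=\tfrac12\big(\varphi_\tau/b_\tau-r\big)$$
is orthogonal to $p$ and $r$, and hence to $Z$ and $Q$. By Gaussian integration by parts, $\mathbb E\partial_zh=\mathbb E\partial_qh=0$. The next variance is
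$$\tau'=2\,\mathbb E|h|^2=\frac{\nu(1-b_\tau)}{2b_\tau},$$
as in the algorithm.

Put $s=1/(1+\tau)$. Cauchy–Schwarz gives
$$\frac12\ge b_\tau\ge\frac{(\mathbb E|\hat z|)^2}{\mathbb E(2|\hat z|^2+\nu)}=\frac{\pi s}{4(1+s)} .$$
Therefore, for $\tau\le17/14$,
$$\frac15\le\frac{\tau'}\tau\le\frac12\Big(\frac{4(1+s)}\pi-s\Big)\le\frac4\pi-\frac12<0.78 .$$

Continue the auxiliary run from $\tilde v$ for $\lceil\ell^2\rceil$ steps with these functions $h$. The lower bound on $\tau'/\tau$ gives the derivative bounds required by Proposition 5. So whp its final vectors are within $\sqrt n\,e^{-c_0\ell^2}$ of $x$.

Whp $\max_l\|y_l\|_\infty\le\Lambda$. The $t$th step of Stage 2 is then $\Lambda5^t$-Lipschitz, and the whole stage is $e^{O(\ell^4)}$-Lipschitz. The initial discrepancy $\sqrt n\,e^{-c_0\ell^5}$ therefore stays negligible. Whp the output of Stage 2 satisfies
$$\min_\phi\|v_1-e^{i\phi}x\|\le2\sqrt n\,e^{-c_0\ell^2}\le\frac{\sqrt n}{12\Lambda_0}.$$

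**Stage 3.** Work on the event of Proposition 7. After a choice of phase, write $u=x+v$ with $\|v\|$ minimal, so that $\operatorname{Im}\langle x,v\rangle=0$. Suppose that $\|v\|\le\sqrt n/(12\Lambda_0)$. Expanding the squares gives
$$\mathcal L(u)\ge2\Phi(v)-3\|v\|^2\ge\frac{\sqrt n\|v\|}{\Lambda_0}\ge12\|v\|^2,$$
$$\operatorname{Re}\langle\gamma,v\rangle\ge\mathcal L(u)-3\|v\|^2\ge\tfrac34\mathcal L(u).$$
Also $\|\gamma\|\le6\|u\|\le12\sqrt n$. So the next error $v^+$ satisfies
$$\|v^+\|^2\le\|v\|^2-\frac{\mathcal L(u)^2}{2\|\gamma\|^2}\le\Big(1-\frac1{288\Lambda_0^2}\Big)\|v\|^2 .$$

Thus $O(\Lambda_0^2\log(1/\delta))$ steps give accuracy $\delta$. Every step of every stage uses a bounded number of fast Fourier transforms. This proves part 1.

**Part 2.** By Hoeffding's inequality, $FD_0x$ is whp flat with $A=1$. Apply part 1 conditionally on $D_0$, and then invert $FD_0$.

**Part 3.** Normalize the two patterns and delete one redundant entry from each. This defines a real-analytic map $\mathbb{CP}^{n-1}\to\mathbb R^{2n-2}$. It attains its maximal rank on an open set of full measure.

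If this rank is less than $2n-2$, the fibres through that set have positive dimension. Otherwise, suppose that a point of that set were alone in its fibre. Its image would be a regular value with exactly one preimage. But the map is not surjective, so its degree modulo $2$ is zero. This is a contradiction. ∎

**Scope.** The guarantees hold for each fixed signal, not for all signals simultaneously. The proofs use continuous uniform phases, and Theorem 1 assumes noiseless data. We have not optimized the powers of $\log n$.

## References

- [BB] S. Belinschi, H. Bercovici, Atoms and regularity for measures in a partially defined free convolution semigroup, *Math. Z.*, 2004.
- [BC] C. Bordenave, B. Collins, Eigenvalues of random lifts and polynomials of random permutation matrices, *Ann. of Math.*, 2019.
- [CESV] E. Candès, Y. Eldar, T. Strohmer, V. Voroninski, Phase retrieval via matrix completion, *SIAM J. Imaging Sci.*, 2013.
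- [CJWX] J.-F. Cai, Z. Jin, T. Wu, R. Xia, Stable recovery and benign overparameterized landscapes for phase retrieval from coded diffraction patterns, arXiv:2609.30825.
- [CLS] E. Candès, X. Li, M. Soltanolkotabi, Phase retrieval from coded diffraction patterns, *Appl. Comput. Harmon. Anal.*, 2015.
- [DB] R. Dudeja, M. Bakhshizadeh, Universality of linearized message passing for phase retrieval with structured sensing matrices, arXiv:2008.10503.
- [DBMM] R. Dudeja, M. Bakhshizadeh, J. Ma, A. Maleki, Analysis of spectral methods for phase retrieval with random orthogonal matrices, arXiv:1903.02676.
- [DDP] D. Davis, D. Drusvyatskiy, C. Paquette, The nonsmooth landscape of phase retrieval, *IMA J. Numer. Anal.*, 2020.
- [DLS] R. Dudeja, Y. M. Lu, S. Sen, Universality of approximate message passing with semirandom matrices, *Ann. Probab.*, 2023.
- [FS] A. Fannjiang, T. Strohmer, The numerics of phase retrieval, *Acta Numerica*, 2020.
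- [FSC] S. Flammia, A. Silberfarb, C. Caves, Minimal informationally complete measurements for pure states, *Found. Phys.*, 2005.
- [GJKP] N. Gorini, C. Jones, D. Kunisky, L. Pesenti, Universality of first-order methods on random and deterministic matrices, arXiv:2604.11729.
- [GKK] D. Gross, F. Krahmer, R. Kueng, Improved recovery guarantees for phase retrieval from coded diffraction patterns, arXiv:1402.6286.
- [HBT] Z. Hu et al., Single-shot coded diffraction phase retrieval, arXiv:2610.17064.
- [HL] G. Huang, S. Li, PhaseLift for coded diffraction patterns: optimal sampling rate, arXiv:2608.02450.
- [HW] M. Huang, T. Wang, The Gauss–Newton method for phase retrieval from coded diffraction patterns, arXiv:2610.18021.
- [LAL] W. Luo, W. Alghamdi, Y. M. Lu, Optimal spectral initialization for signal recovery with applications to phase retrieval, arXiv:1811.04420.
- [Le] M. Ledoux, *The Concentration of Measure Phenomenon*, AMS, 2001. For (1), see S. Aida, D. Stroock, *Math. Res. Lett.*, 1994.
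- [LL] Y. M. Lu, G. Li, Phase transitions of spectral initialization for high-dimensional nonconvex estimation, arXiv:1702.06435.
- [MDX] J. Ma, R. Dudeja, J. Xu, A. Maleki, X. Wang, Spectral method for phase retrieval: an expectation propagation perspective, *IEEE Trans. Inf. Theory*, 2021.
- [MKLZ] A. Maillard, F. Krzakala, Y. M. Lu, L. Zdeborová, Construction of optimal spectral methods in phase retrieval, *MSML*, 2021.
- [MM] M. Mondelli, A. Montanari, Fundamental limits of weak recovery with applications to phase retrieval, arXiv:1708.05932.
- [MV] M. Mondelli, R. Venkataramanan, Approximate message passing with spectral initialization for generalized linear models, *AISTATS*, 2021.
- [RV] M. Rudelson, R. Vershynin, On sparse reconstruction from Fourier and Gaussian measurements, *Comm. Pure Appl. Math.*, 2008.
- [SRF] P. Schniter, S. Rangan, A. Fletcher, Vector approximate message passing for the generalized linear model, *Asilomar*, 2016.
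- [WZF] T. Wang, X. Zhong, Z. Fan, Universality of approximate message passing algorithms and tensor networks, *Ann. Appl. Probab.*, 2024.
- [ZJVM] Y. Zhang, H. C. Ji, R. Venkataramanan, M. Mondelli, Optimal estimation in orthogonally invariant generalized linear models, arXiv:2602.09240.
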